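\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\dis}{dist}
\DeclareMathOperator{\Cell}{Cell}
\newcommand{\G}{\Gamma}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\title{The Apollonian gasket has the least Hausdorff dimension of all circle packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that the set left uncovered by any family of disjoint round disks in the sphere, other than a pair of complementary disks, has Hausdorff dimension at least $1.3056\ldots$, the dimension of the Apollonian gasket. This settles a conjecture which goes back to Melzak (1966), and replaces Larman's bound $1.03$ by the sharp one. In particular, if the region of discontinuity of a Kleinian group is a union of disjoint round disks and the limit set has smaller dimension than the gasket, then the limit set is a round circle. The proof uses no numerical computation.
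\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Theorem}
A \emph{disk} is one of the two open sets bounded by a round circle in the sphere $S^2=\partial\HH$. A \emph{packing} is a family $\cP$ of pairwise disjoint disks, and its \emph{residual set} is
\[\Lambda_\cP=S^2-\bigcup_{D\in\cP}D.\]
Start with four mutually tangent disks, inscribe a disk in each curvilinear triangle between them, and repeat indefinitely. The result is the \emph{Apollonian packing}, and its residual set is the \emph{Apollonian gasket}. Throughout the paper
\[\delta=1.305686728\ldots\]
is the Hausdorff dimension of the gasket \cite{Boyd,McM,VW}. About its value we will use only that $1<\delta<2$.

For a Kleinian group $\G$, that is, a discrete group of isometries of $\HH$, we write $\Lambda_\G$ for the limit set, $\Omega_\G$ for its complement in $S^2$, and $\mathfrak{D}_\G$ for the Hausdorff dimension of $\Lambda_\G$. Packings give rise to Kleinian groups in two ways. The disks may be paired by the generators, as in a classical Schottky group. Then $\mathfrak{D}_\G$ is bounded away from $2$ by a theorem of Doyle \cite{Doyle}, which followed work of Phillips--Sarnak \cite{PS} in higher dimensions. In the opposite direction, the theorem of Hou \cite{Hou} says that a finitely generated non-elementary group of small enough dimension is virtually a classical Schottky group. Alternatively the disks may be the components of $\Omega_\G$, as for the fundamental group of a finite-volume hyperbolic $3$-manifold with totally geodesic boundary. Then $\Lambda_\G=\Lambda_\cP$, and the basic question is how small its dimension can be.

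The question makes sense without any group. Larman \cite{Larman} proved in 1967 that the residual set of an arbitrary packing of disks in the plane has dimension at least $1.03$, and we know of no better bound in the literature. The conjecture that the Apollonian packing is extremal goes back to Melzak \cite{Melzak}, who considered the exponent of convergence of the radii. Our main result is the following, where $\cH^\delta$ denotes $\delta$-dimensional Hausdorff measure.

\begin{thm}\label{main}
Let $\cP$ be a packing which does not consist of two complementary disks. Then $\cH^\delta(\Lambda_\cP\cap N)>0$ for every open set $N$ that meets $\Lambda_\cP$. In particular, the Hausdorff dimension of $\Lambda_\cP$ is at least that of the Apollonian gasket.
\end{thm}

No symmetry, tangency or self-similarity is assumed. Roundness of the disks is essential: Maio--Ntalampekos \cite{MN} have packings by smooth convex curves with residual set of dimension one.

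Theorem \ref{main} comes from an estimate for finitely many disks which is independent of their number. Here is an explicit form of it.

\begin{thm}\label{content}
Let $\cP$ be a packing by disks of spherical radius at most $\arccos(1/\sqrt3)$. If $\Lambda_\cP$ is covered by disks of spherical radii $\sigma_1,\sigma_2,\ldots$, then $\sum_j\sigma_j^\delta\ge1$.
\end{thm}

For the Apollonian packing of a planar disk, the exponent of convergence of the radii equals $\delta$ \cite{Boyd}. Hence the next corollary says that this packing has the least possible exponent, which is Melzak's form of the problem.

\begin{cor}\label{melzak}
Suppose that two or more disjoint disks, of Euclidean radii $r_1,r_2,\ldots$, lie in a bounded domain of the plane and cover almost all of it. Then $\sum_i r_i^\delta=\infty$.
\end{cor}

For Kleinian groups we obtain a sharp dimension gap.

\begin{cor}\label{klein}
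Let $\G$ be a Kleinian group.
\begin{itemize}
\item[(i)] If every component of $\Omega_\G$ is a round disk and $\mathfrak{D}_\G<\delta$, then $\Lambda_\G$ is a round circle.
\item[(ii)] If the convex core of $\HH/\G$ is a $3$-manifold of finite volume with nonempty totally geodesic boundary, then the bottom of the spectrum of $\HH/\G$ is at most $\delta(2-\delta)=0.9065\ldots$.
\end{itemize}
Both constants are optimal.
\end{cor}

Part (ii) is a spectral counterpart of Miyamoto's sharp lower bound for the volume of such a manifold in terms of the area of its boundary \cite{Miy}.

\subsection{Strategy of the proof}
Set $\lambda=\delta(2-\delta)$. Given finitely many disjoint disks, we construct a bounded positive function $f$ on $\HH$ which satisfies $\Delta f+\lambda f\ge0$ and decays over the disks. It is assembled from isometric copies of the base eigenfunction $\varphi$ of the Apollonian gasket.
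\begin{itemize}
\item\emph{Monotonicity}:
The symmetry group of the gasket is generated by reflections in the four walls of a polyhedron $R$. We show that $\varphi$ is monotone on $R$ along six Killing fields, one for each pair of walls. The reason is that the Coxeter diagram is a path, so that averaging over any of the four reflections preserves the cone spanned by these fields.
\item\emph{Voronoi cells}:
The Voronoi cells of the planes over the given disks are cut into pieces which can be compared with $R$. The geometric input is the size of three, or four, equal disjoint caps on a sphere.
\item\emph{The subsolution}:
On each piece, $f$ is a maximum over a family of copies of $\varphi$. Monotonicity shows that, away from finitely many curves, an eigenfunction touches $f$ from below to second order.
\item\emph{Maximum principle}:
A cover of the residual set gives a supersolution of size at most $\sum\sigma_j^\delta$, and it must dominate $f$.
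\end{itemize}
Comparing pieces of Voronoi cells with the chamber of a regular configuration is the method of Rogers \cite{Rogers}, B\"or\"oczky \cite{Bor} and Miyamoto \cite{Miy} for volumes. The use of the Laplacian to estimate dimension is due to Patterson and Sullivan, and was applied to configurations of disks in \cite{PS,Doyle}. Our proof of monotonicity is related to the coupling arguments of Atar--Burdzy \cite{AB}, and to the description of the derivative of reflected Brownian motion by a product of projections \cite{Andres}.

\subsection{Organization of the paper}
Section 2 fixes notation. In Section 3 we prove the monotonicity of $\varphi$, and in Section 4 we modify $\varphi$ beyond one wall of $R$. Section 5 describes the Voronoi cells of a finite packing. The function $f$ is defined in Section 6 and shown to be a subsolution in Section 7. Section 8 contains the covering estimate, from which all the results above are deduced in Section 9.

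\section{Notations}
We work in the hyperboloid model
\[\HH=\{x\in\mathbb{R}^4:\langle x,x\rangle=-1,\ x_0>0\},\qquad \langle x,y\rangle=-x_0y_0+x_1y_1+x_2y_2+x_3y_3.\]
\begin{nota}\text{}
\begin{itemize}
\item $\Pi_D\subset\HH$ is the plane bounded by $\partial D$, and $t_D$ is the signed distance to $\Pi_D$, negative on the side facing $D$.
\item $\sigma_D(x)\in(0,\pi)$ is the angular radius of $D$ seen from $x$. It is given by
\begin{equation}\label{angle}
\cos\sigma_D=\tanh t_D,\qquad \sin\sigma_D=1/\cosh t_D,\qquad \tan(\sigma_D/2)=e^{-t_D}.
\end{equation}
\item When a disk $D$ is fixed we write $x=(z,t)$, where $z\in\Pi_D$ is the point nearest to $x$ and $t=t_D(x)$.
\item The heights $h_3<h_4$ are defined by $\tanh h_3=1/2$ and $\tanh h_4=1/\sqrt3$.
\item $L=\Delta+\lambda$, where $\Delta=\operatorname{div}\operatorname{grad}$ and $\lambda=\delta(2-\delta)\in(0,1)$.
\end{itemize}
\end{nota}
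\begin{nota}
A continuous function $f$ is \emph{supported at} $x$ if there is a $C^2$ function $e$ near $x$ with
\[e\le f\ \text{ near }x,\qquad e(x)=f(x),\qquad Le(x)\ge0.\]
It is enough to have $e\le f+O(\dis(\cdot,x)^3)$ in place of $e\le f$, because $\dis(\cdot,x)^3$ is $C^2$ and vanishes to second order at $x$.
\end{nota}

\section{The Apollonian Group and Its Base Eigenfunction}
Define linear forms $\alpha_i=\langle n_i,\cdot\rangle$ by
\[\alpha_1=\tfrac12(x_0-x_2-2x_3),\quad\alpha_2=x_2,\quad\alpha_3=\tfrac12(x_0-2x_1-x_2),\quad\alpha_4=x_1.\]
The $n_i$ are unit vectors, and
\begin{equation}\label{gram}
\langle n_1,n_2\rangle=\langle n_2,n_3\rangle=-\tfrac12,\quad\langle n_3,n_4\rangle=-1,\quad\langle n_i,n_j\rangle=0\ \text{ if }|i-j|>1.
\end{equation}
So the reflections $r_i$ in the planes $\alpha_i=0$ generate a discrete, geometrically finite group $\G_A$ with fundamental polyhedron
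\[R=\{x\in\HH:\alpha_i(x)\ge0\text{ for all }i\}.\]
We call $R\cap\{\alpha_i=0\}$ \emph{wall} $i$. The four forms
\[x_3,\qquad x_0-x_2-x_3,\qquad x_0+x_2-x_3,\qquad 2x_0-2x_1-x_3\]
are the functions $\sinh t_D$ of four mutually tangent disks. The reflections $r_1,r_2,r_3$ permute these disks, and $r_4$ is the inversion in the circle orthogonal to the first three. Thus $\G_A$ is the usual Apollonian group extended by the symmetric group on four letters, and its limit set is the gasket.

We use the coordinates $(z,t)$ of the plane $\Pi=\{x_3=0\}$, so that $x=z\cosh t+e_3\sinh t$ with $e_3=(0,0,0,1)$. Let $\cT\subset\Pi$ be the triangle with vertices
\[P=(1,0,0,0),\qquad V=\tfrac1{\sqrt3}(2,1,0,0)\]
and ideal vertex $\xi=(1,0,1,0)$. Its angles at $P$ and $V$ are $\pi/2$ and $\pi/3$. Its sides $PV$, $V\xi$, $P\xi$ lie in walls $2$, $3$, $4$, and the length $\ell_0$ of $PV$ satisfies $\cosh\ell_0=2/\sqrt3$. We have
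\[R=\{(z,t):z\in\cT,\ \tanh t\le\tfrac12(z_0-z_2)\}.\]
The finite vertices of $R$ are $(P,h_3)$ and $(V,h_4)$. They are positive multiples of the vectors
\[p=(2,0,0,1),\qquad v=(2,1,0,1).\]

\begin{thm}[Sullivan \cite{Sul84,Sul87}, see also \cite{LP}]\label{sullivan}
Let $\G$ be a geometrically finite Kleinian group with $s=\mathfrak{D}_\G>1$. Then the bottom of the spectrum of $-\Delta$ on $L^2(\HH/\G)$ is $s(2-s)$, and it is a simple eigenvalue. The eigenfunction is the integral of the $s$-th power of the Poisson kernel against a finite positive measure on $\Lambda_\G$.
\end{thm}

Groups containing reflections are covered by passing to a torsion-free, orientation-preserving normal subgroup of finite index. Let $\varphi>0$ be this eigenfunction for $\G_A$. It is a smooth $\G_A$-invariant function on $\HH$ with $L\varphi=0$. We normalize it by $\varphi(V,h_4)=1$.

Consider the Killing fields
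\[Y_{ij}(x)=\alpha_i(x)\,n_j-\alpha_j(x)\,n_i.\]

\begin{prop}[Monotonicity]\label{mono}
$Y_{ij}\varphi\ge0$ on $R$ whenever $i<j$.
\end{prop}
\begin{proof}
Let $\cC$ be the convex cone spanned by the $Y_{ij}$ with $i<j$. We first show that
\begin{equation}\label{cone}
\tfrac12(Y+r_kY)\in\cC\qquad\text{for all }Y\in\cC\text{ and all }k.
\end{equation}
For $i\ne k$ we have $r_kn_i=n_i+c_{ki}n_k$. By (\ref{gram}), $c_{ki}\ge0$, and $c_{ki}=0$ unless $|k-i|=1$. Let $i<j$. If $k\in\{i,j\}$ then $r_kY_{ij}=-Y_{ij}$. Otherwise
\[r_kY_{ij}=Y_{ij}+c_{ki}Y_{kj}+c_{kj}Y_{ik}.\]
Here $c_{ki}\neq0$ forces $k<j$, and $c_{kj}\ne0$ forces $i<k$. This proves (\ref{cone}).

Let $\psi$ be the $\G_A$-invariant function equal to $\max(x_3,0)$ on $R$. It is bounded and Lipschitz, and it lies in $L^2(R)$ because $R\cap\{x_3\ge0\}$ has finite volume. We have $Y_{1j}x_3=\alpha_j$ for $j>1$, and $Y_{ij}x_3=0$ for $1<i<j$. Hence $Y\psi\ge0$ almost everywhere on $R$ for every $Y\in\cC$.

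We claim that the heat semigroup preserves this property. Let $X_s$ be the Brownian motion with generator $\Delta$. The semigroup commutes with isometries and $|Y\psi|$ grows at most exponentially, so
\[Ye^{s\Delta}\psi(x)=\mathbb{E}_x[(Y\psi)(X_s)],\]
and the expectation converges absolutely.

The mirrors of $\G_A$ form a locally finite family of planes. Let $x$ lie on at most one of them. Almost surely $X$ never meets the intersection of two mirrors, since geodesics are polar. Put $T_0=0$, and let $T_{m+1}$ be the first time after $T_m$ at which $X$ hits a mirror not containing $X_{T_m}$. Then $T_m\to\infty$ almost surely. Therefore the expectation above is the sum over $m\ge0$ of
\[u_m(x,Y,s)=\mathbb{E}_x\big[(Y\psi)(X_s);\ T_m\le s<T_{m+1}\big].\]
These terms are linear in $Y$, and $u_m(\gamma x,\gamma Y,s)=u_m(x,Y,s)$ for $\gamma\in\G_A$. The strong Markov property gives
\begin{equation}\label{markov}
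u_{m+1}(x,Y,s)=\mathbb{E}_x\big[u_m(X_{T_1},Y,s-T_1);\ T_1<s\big].
\end{equation}

We show by induction on $m$ that $u_m(x,Y,s)\ge0$ for $x\in R$ and $Y\in\cC$. If $x$ is in the interior of $R$, then $X$ stays in $R$ until time $T_1$. The case $m=0$ is then clear, and the inductive step is (\ref{markov}). If $x$ is on wall $k$, then $r_kx=x$. So we can replace $Y$ by $\frac12(Y+r_kY)$ without changing $u_m$, and by (\ref{cone}) we may assume $r_kY=Y$. Now $X$ stays in $R\cup r_kR$ until time $T_1$, and the functions $Y\psi$ and $u_m(\cdot,Y,\cdot)$ are $r_k$-invariant. Hence the same argument applies. This proves the claim.

By Theorem \ref{sullivan} and the spectral theorem, $e^{\lambda s}e^{s\Delta}\psi$ converges in $L^2(R)$ to a positive multiple of $\varphi$ as $s\to\infty$. The inequalities $Ye^{s\Delta}\psi\ge0$ pass to the limit as distributions on the interior of $R$, and $\varphi$ is smooth.
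\end{proof}

\begin{cor}\label{profile}
The function $F(t)=\varphi(V,\min(t,h_4))$ is nondecreasing, equals $1$ for $t\ge h_4$, and is $O(e^{\delta t})$ as $t\to-\infty$. Moreover $\varphi(z,t)\le F(t)$ on all of $\HH$.
\end{cor}
\begin{proof}
The line $\{(V,t)\}$ is the fixed set of the rotation $r_2r_3$, so the gradient of $\varphi$ is tangent to it. On this line $Y_{14}x_3=x_1>0$. Hence $F$ is nondecreasing by Proposition \ref{mono}. As $t\to-\infty$ the line tends to a point outside the gasket, and the integral formula of Theorem \ref{sullivan} gives the decay.

Let $x\in R$. The flow of $Y_{34}$ preserves $t$ and $\alpha_1$, does not decrease $\alpha_2$ or $\alpha_4$, and carries $x$ to wall $3$. The field $Y_{23}+Y_{24}+\frac12Y_{34}$ generates the translation along the side $\xi V$ towards $V$. It preserves $t$ and $\alpha_3$ and increases $\alpha_1$, so it carries our point on to $(V,t)$ within $R$. By Proposition \ref{mono}, $\varphi(x)\le F(t)$.

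An arbitrary $x$ is brought into $R$ by repeatedly applying an $r_i$ for which $\alpha_i(x)<0$. Such a step changes $x_3$ by $2\alpha_1(x)<0$ if $i=1$, and does not change $x_3$ otherwise. So the inequality holds everywhere.
\end{proof}

\section{Extension of the Base Eigenfunction}
The Voronoi cells of a general packing will reach beyond wall $1$. We extend $\varphi$ to this region by rotating about the geodesic through $(P,h_3)$ and $(V,h_4)$, which we call the \emph{axis}.

Define $\varrho\ge0$ and $\theta\in(-\pi,\pi]$, with $\theta=0$ when $\varrho=0$, and two linear forms $A,B$ by
\begin{gather*}
\varrho\cos\theta=\tfrac1{\sqrt3}(x_0-2x_3),\qquad\varrho\sin\theta=x_2,\\
A=-\langle x,p\rangle=2x_0-x_3,\qquad B=-\langle x,v\rangle=A-x_1.
\end{gather*}
The axis is $\varrho=0$, and $\theta$ is the angle around it. On $\HH$, $A$ and $B$ are increasing functions of the distances to $(P,h_3)$ and $(V,h_4)$. Direct computation gives
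\begin{gather}
\langle x,x\rangle=-\tfrac13A^2+x_1^2+\varrho^2,\qquad 3x_3=A-2\sqrt3\,\varrho\cos\theta,\label{cyl1}\\
\alpha_1=\varrho\sin(\tfrac\pi3-\theta),\qquad\alpha_3=\tfrac13(A-3x_1)-\tfrac1{\sqrt3}\,\varrho\cos(\theta-\tfrac\pi3),\label{cyl2}
\end{gather}
as well as $Y_{12}=\frac{\sqrt3}2\partial_\theta$ and
\begin{equation}\label{YAB}
Y_{23}(A,B)=(-x_2,0),\quad Y_{24}(A,B)=(0,-x_2),\quad Y_{34}(A,B)=(x_1,-\alpha_3).
\end{equation}

\begin{defn}
Let $q:\HH\to\HH$ be the continuous map which keeps $A$ and $\varrho$, replaces $x_1$ by $|x_1|$, and replaces $\theta$ by $\min(|\theta|,\pi/3)$. Set
\[\Phi=\varphi\circ q,\qquad\cO=\{x\in\HH:\alpha_3(qx)>0\}.\]
\end{defn}
The set $\cO$ is open and $q(\cO)\subset R$. The function $\Phi$ is continuous, is invariant under $r_2$ and $r_4$, and equals $\varphi$ where $|\theta|\le\pi/3$. By (\ref{cyl1}), $q$ does not increase $x_3$. So $\Phi(z,t)\le F(t)$ everywhere.

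\begin{lem}\label{ext}\text{}
\begin{itemize}
\item[(a)] $\Phi$ is supported at every point of $\cO$. Near a point of the axis we have $\Phi=\bar\varphi+O(\varrho^3)$, where $\bar\varphi$ depends only on $A$ and $B$, and $L\bar\varphi=0$.
\item[(b)] Where $|\theta|>\pi/3$, the function $\Phi$ depends only on $A$ and $B$. At such points of $\cO$ with $x_1\ge0$, its partial derivatives in $A$ and in $B$ are nonpositive.
\item[(c)] Within $\cO\cap\{x_1\ge0,\ x_2\ge0\}$, the value $\Phi(z,t)$ does not decrease when $z$ is rotated about $V$ so as to approach $P$, or about $P$ so as to approach $V$.
\item[(d)] Let $t\le h_4$. Then $(z,t)\in\cO$ for every $z\in[P,V]-\{V\}$, and $\Phi(z,t)$ does not decrease as $z$ moves along this segment towards $V$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Let $\bar\varphi$ be the average of $\varphi$ over all rotations about the axis. Since $\varphi$ is invariant under the rotation $r_1r_2$ of order three, $\varphi=\bar\varphi+O(\varrho^3)$. Hence also $\Phi=\bar\varphi+O(\varrho^3)$, and $\Phi$ is supported on the axis.

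Let $x\in\cO$ be off the axis. We may assume $\theta(x)\ge0$. If $\theta(x)<\pi/3$, then $\Phi=\varphi$ near $x$. Otherwise let $g$ be the rotation about the axis through the angle $\pi/3-\theta(x)$. Near $gx$, the function $\varphi$ is largest in the variable $\theta$ at $\theta=\pi/3$. This follows from $Y_{12}\varphi\ge0$ on $R$ and invariance under $r_1$ and $r_4$. So $\varphi\circ g\le\Phi$ near $x$, with equality at $x$.

(b) Write $\varphi=\Theta(A,B)$ on the part of wall $1$ off the axis. At the points of $\cO$ in question, $\Phi=\Theta(A,B)$. On wall $1$ we have $\partial_\theta\varphi=0$, so $d\varphi=\Theta_A\,dA+\Theta_B\,dB$ there. Proposition \ref{mono} and (\ref{YAB}) now give
\begin{equation}\label{Theta}
\Theta_A\le0,\qquad\Theta_B\le0,\qquad x_1\Theta_A-\alpha_3(qx)\,\Theta_B\ge0.
\end{equation}

(c) The two rotations are the flows of $Y_{23}$ and $Y_{24}$. The function $\Phi$ is $C^1$ off the axis. Where $\theta\le\pi/3$ we apply Proposition \ref{mono}, and where $\theta>\pi/3$ we apply (\ref{YAB}) and (\ref{Theta}).

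(d) Let $x=(z,t)$ with $z=(\cosh u,\sinh u,0,0)$ and $0\le u<\ell_0$. Then $\theta$ is $0$ or $\pi$. The motion towards $V$ is the flow of
\[Y=x_1\partial_0+x_0\partial_1=2Y_{34}+Y_{24}.\]
If $\theta=0$, then $qx=x$, $\alpha_3(x)>0$, and $Y\varphi\ge0$. If $\theta=\pi$, then $x_0<2x_3$. Since $e^{\ell_0}=\sqrt3$, formula (\ref{cyl2}) gives
\[\alpha_3(qx)=x_0-x_1-x_3=e^{-u}\cosh t-\sinh t>0.\]
Moreover, by (\ref{Theta}),
\[Y\Phi=2x_1\Theta_A+(2x_1-x_0)\Theta_B=2\big(x_1\Theta_A-\alpha_3(qx)\Theta_B\big)+(x_0-2x_3)\Theta_B\ge0.\qedhere\]
\end{proof}

For $0\le\ell\le\ell_0$ and $t\le h_4$ we set $W(\ell,t)=\Phi(z,t)$, where $z$ is the point of $[P,V]$ at distance $\ell$ from $V$. By (d), $W$ is nonincreasing in $\ell$. Also $W(0,t)=F(t)$.

\section{Voronoi Cells of Disjoint Disks}
\begin{lem}\label{caps}
Let $m\in\{3,4\}$ and $x\in\HH$. If $m$ disjoint disks all satisfy $t_D(x)\le h_m$, then they are mutually tangent and all satisfy $t_D(x)=h_m$.
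\end{lem}
\begin{proof}
By (\ref{angle}), the disks seen from $x$ have angular radii at least $\sigma$, where $\cos2\sigma=-1/(m-1)$. So the unit vectors $u_i$ pointing to their centers have pairwise products at most $-1/(m-1)$. Since $|\sum u_i|^2\ge0$, all these inequalities are equalities.
\end{proof}

From here to the end of Section 8, $\cP$ is a nonempty finite packing whose disks have disjoint closures. For $D\in\cP$ let
\[\Cell(D)=\{x\in\HH:t_D(x)\le t_{D'}(x)\text{ for all }D'\in\cP\}.\]
Fix $D$ and use its coordinates $(z,t)$. For another disk $D'\in\cP$, let $d$ be the distance between $\Pi_D$ and $\Pi_{D'}$, and let $O\in\Pi_D$ be the foot of their common perpendicular. Then
\[\sinh t_{D'}=\cosh t\,\sinh d\,\cosh\dis(z,O)-\sinh t\,\cosh d.\]
Consequently $t_D\le t_{D'}$ if and only if $\tanh t\le\tau_{D'}(z)$, where
\[\tau_{D'}(z)=\tanh(d/2)\cosh\dis(z,O).\]
The function $\tau_{D'}$ is the restriction of a linear form to $\Pi_D$.

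\begin{defn}
A point $z\in\Pi_D$ is \emph{free} if $\tau_{D'}(z)\ge1/\sqrt3$ for all $D'\ne D$. The disk $D'$ is a \emph{neighbor} of $D$ if $\tanh(d/2)<1/\sqrt3$. A neighbor is \emph{near} if $\tanh(d/2)<1/2$, and \emph{far} otherwise. To a neighbor we associate
\begin{gather*}
U=\{\tau_{D'}\le1/\sqrt3\},\qquad U_0=\{\tau_{D'}\le1/2\},\\
C=\{z\in U:\tau_{D'}(z)\le\tau_{D''}(z)\text{ for all }D''\ne D\}.
\end{gather*}
We call $C$ a \emph{face} of $D$.
\end{defn}
Both $U$ and $U_0$ are closed hyperbolic disks centered at $O$, except that $U_0$ is empty or a point for a far neighbor. The faces and the set of free points form a finite closed cover of $\Pi_D$. The free points of $C$ are the points of $C\cap\partial U$.

\begin{lem}\label{face}
The face $C$ is obtained from $U$ by cutting off finitely many circular segments along geodesic chords. The closed segments are disjoint from each other, from $O$, and from $U_0$. In particular the endpoints of the chords are free. A point of two faces of $D$ is either free or lies on a chord common to both.
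\end{lem}
\begin{proof}
Seen from the midpoint of the common perpendicular, $D$ and $D'$ are antipodal and have equal angular radii greater than $\pi/4$. Any other disk $D''$ lies in the band between them and so looks strictly smaller. This says that $\tau_{D'}(O)<\tau_{D''}(O)$. Hence $\{\tau_{D''}\le\tau_{D'}\}$ is empty or is a half-plane which misses $O$.

If $z\in U$ were in two of these half-planes, then four disks would have signed distance at most $h_4$ at the point $(z,h_4)$. If $z\in U_0$ were in one of them, then three disks would have signed distance at most $h_3$ at $(z,h_3)$. Lemma \ref{caps} excludes both. Finally, the chord $\{\tau_{D'}=\tau_{D''}\le1/\sqrt3\}$ is symmetric in $D'$ and $D''$.
\end{proof}

Let $\iota$ be the reflection in the bisector $\{t_D=t_{D'}\}$. It exchanges $D$ and $D'$. A point $z\in U$ belongs to $C$ exactly when the point of the bisector over $z$ lies in $\Cell(D)\cap\Cell(D')$. Therefore $\iota$ carries $C$, with its center and its free points, to the corresponding face of $D'$.

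\section{Construction of the Subsolution}
Let $C$ be a face of $D$. For $z\in C$ let $V'$ be a free point of $C$ nearest to $z$, and set
\[\rho(z)=\dis(z,O),\qquad\ell(z)=\dis(z,V').\]
For $z\neq O$, the distance from $z$ to a point of $\partial U$ increases with the angle that the two points subtend at $O$. So Lemma \ref{face} leaves two possibilities:
\begin{itemize}
\item[$(*)$] either $z\in[O,V']$, or $V'$ is an endpoint of a chord with midpoint $M$ and $z$ lies in the right triangle $OMV'$.
\end{itemize}

Suppose that the neighbor is near. Let $O_*$ be the point on the side $P\xi$ of $\cT$ whose distance from $P$ is the radius of $U_0$. Since $\cosh\ell_0=2/\sqrt3$, its distance from $V$ is the radius of $U$. Let $\cT_*\subset\cT$ be the closed triangle $O_*PV$. There is an isometry $\Pi_D\to\Pi$ which takes $O$ to $O_*$ and $V'$ to $V$, and takes $z$ to a point $\hat z$ on the same closed side of the line $O_*V$ as $P$. We call it the \emph{chart} at $z$. In the chart, the line $PV$ is tangent to $U_0$ at $P$.

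We say that $z$ is \emph{inner} if $\hat z\in\cT_*$, and \emph{outer} otherwise. If the neighbor is far, all points of $C$ are called outer.

\begin{lem}\label{position}\text{}
\begin{itemize}
\item[(a)] For a near neighbor and $z\ne O$ we have $\angle\hat zO_*V<\angle PO_*V$.
\item[(b)] Interior points of chords are outer.
\item[(c)] If $z$ is outer then $\ell(z)\le\ell_0$, and the inequality is strict if $z\neq O$.
\item[(d)] If $z\in\cT_*-\{V\}$ and $\tanh t\le\tanh(d/2)\cosh\dis(z,O_*)$, then $(z,t)\in\cO$.
\end{itemize}
\end{lem}
\begin{proof}
Let the neighbor be near. A chord ending at $V'$ misses $U_0$, so in the chart it leaves $V$ outside the tangent $VP$. With $(*)$ this gives (a) and (b). It also shows that $O_*M$ crosses $[P,V]$ at a point $J\ne P$. An outer point lies in the triangle $JMV$, which has a right angle at $M$. Hence $\ell(z)\le\dis(J,V)<\ell_0$. For a far neighbor the radius of $U$ is at most $\ell_0$, and (c) follows directly from $(*)$.

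For (d), let $x=(z,t)$. If $\theta\le\pi/3$ then $qx=x$ and $\alpha_3(x)>0$. Let $\theta>\pi/3$. By hypothesis
\[x=c_1\big(O_*+\tanh(d/2)e_3\big)+c_2p+x_1v-c_3e_3,\qquad c_i\ge0,\quad c_1+c_2>0.\]
Write $x'=x-x_1v=y+x_3'e_3$, where $y=c_1O_*+2c_2P$. Then
\[2x_3'\le c_1+2c_2\le\sqrt{-\langle y,y\rangle}.\]
Also $\alpha_1(x')=\alpha_1(x)<0$, so $2x'_3>y_0-y_2>0$. Thus $x'$ is a future timelike vector. By (\ref{cyl1}) applied to $x'$, this means $A-3x_1>\sqrt3\,\varrho$ at $x$. By (\ref{cyl2}) we get $\alpha_3(qx)>0$.
\end{proof}

A circle centered at $O_*$, of radius $\rho$ at most $\dis(O_*,V)$, meets $\cT_*$ in an arc $S(\rho)$ which depends continuously on $\rho$. The arc starts on the side $O_*V$, and the distance to $V$ increases along it. If $\rho\ge\dis(O_*,P)$, it ends at a point $E(\rho)\in[P,V]$.

\begin{defn}\label{def-f}
For $(z,t)\in\Cell(D)$ set
\[f(z,t)=\begin{cases}
F(t)&\text{if $z$ is free},\\
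W(\ell(z),t)&\text{if $z$ is outer},\\
\max\{\Phi(y,t):y\in S(\rho(z)),\ \dis(y,V)\ge\ell(z)\}&\text{if $z$ is inner}.
\end{cases}\]
\end{defn}
In the last two cases $t\le h_4$, since $\tanh t\le\tau_{D'}(z)\le1/\sqrt3$. In the last case $\hat z$ is one of the competing points $y$.

\begin{prop}\label{basic}
The function $f$ is well defined and continuous on $\HH$, and has the following properties.
\begin{itemize}
\item[(a)] $0<f\le F\circ t_D\le1$ for every $D\in\cP$.
\item[(b)] $f(x)=1$ if $\min_Dt_D(x)\ge h_4$.
\item[(c)] $f(x)\ge c_0:=\varphi(P,h_3)$ if $\min_Dt_D(x)=h_3$.
\end{itemize}
\end{prop}
\begin{proof}
On a face, $f$ depends only on the continuous functions $\rho$, $\ell$, $t$. The second and third formulas agree when $\hat z\in[P,V]$, since then $\hat z$ is the only competitor. At a free point of a face they give $F(t)$. At an interior point of a chord common to two faces, both faces give $W(\ell,t)$, where $\ell$ is the distance to the nearer endpoint. So $f$ is well defined and continuous on $\Cell(D)$.

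If $(z,t)\in\Cell(D)$ and $t\ge h_4$, then $z$ is free and $f=1$. This gives (b). If $x\in\Cell(D)\cap\Cell(D')$ and $t<h_4$, then $z$ lies in the face associated with $D'$. The two cells then give the same value, by the symmetry $\iota$. So $f$ is continuous on $\HH$.

Part (a) follows from $\Phi(z,t)\le F(t)$ and the monotonicity of $F$. In (c), write $x=(z,h_3)\in\Cell(D)$. Then $z$ is not in the interior of any $U_0$. So if $z$ is inner, the point $E(\rho(z))$ is a competitor. In all three cases $f(x)\ge W(\ell_0,h_3)=c_0$.
\end{proof}

\section{The Subsolution Inequality}
Let $Z\subset\HH$ be the union of the following finitely many curves:
\begin{itemize}
\item the complete geodesics perpendicular to two of the planes $\Pi_D$;
\item the geodesics on which three of the functions $t_D$ are equal;
\item the circles $\{t_D=t_{D'}=h_4\}$, where $D$ and $D'$ are neighbors.
\end{itemize}

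\begin{prop}\label{sub}
The function $f$ is supported at every point of $\HH-Z$.
\end{prop}
\begin{proof}
Let $x_\circ=(z_\circ,t_\circ)\in\Cell(D)-Z$. An isometry $g:\Pi_D\to\Pi$ will always be extended to $\HH$ by $g(z,t)=(gz,t)$.

\medskip\noindent{\bf Free points.}
Suppose that $z_\circ$ is free, and choose $g$ with $gz_\circ=V$. If $t_\circ>h_4$, then $f=1$ near $x_\circ$, and $L1=\lambda>0$. If $t_\circ=h_4$, then $x_\circ\notin Z$ implies $\tau_{D'}(z_\circ)>1/\sqrt3$ for all $D'\ne D$. So $f=F(t)\ge\varphi\circ g$ near $x_\circ$, with equality at $x_\circ$.

Let $t_\circ<h_4$. Then $x_\circ$ is interior to $\Cell(D)$. Near $(V,t_\circ)$, invariance of $\varphi$ under the rotation $r_2r_3$ of order three gives
\[\Phi(y,t)=\varphi(y,t)=F(t)-\kappa(t)\dis(y,V)^2+O(\dis(y,V)^3),\]
and $\kappa\ge0$ by Corollary \ref{profile}. If $z$ is close to $z_\circ$ and lies in a face, then $z_\circ$ is a free point of that face, so $\ell(z)\le\dis(z,z_\circ)$. Also $f(z,t)\ge\Phi(y,t)$ for some $y$ with $\dis(y,V)=\ell(z)$. If $z$ is free, then $f(z,t)=F(t)$. In both cases
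\[f(z,t)\ge\varphi(gz,t)-O(\dis(z,z_\circ)^3),\]
so $f$ is supported at $x_\circ$.

\medskip
From now on $z_\circ$ is not free. It lies in a face $C$, associated with a neighbor $D'$, and $z_\circ\ne O$. Let $V'$ be a nearest free point of $C$. We will find an isometry $g:\Pi_D\to\Pi$ such that
\begin{equation}\label{touch}
\begin{gathered}
gx_\circ\in\cO,\qquad f(x_\circ)=\Phi(gx_\circ),\\
f(z,t)\ge\Phi(gz,t)\quad\text{for all }(z,t)\in\Cell(D)\text{ near }x_\circ\text{ with }z\in C.
\end{gathered}
\end{equation}
If $D'$ is near, we identify $\Pi_D$ with $\Pi$ by the chart at $z_\circ$. Thus $O=O_*$ and $V'=V$. Since $\ell(z)\le\dis(z,V)$, Definition \ref{def-f} gives
\begin{equation}\label{inner}
f(z,t)\ge\Phi(y,t)\qquad\text{whenever }y\in S(\rho(z))\text{ and }\dis(y,V)\ge\dis(z,V).
\end{equation}
Indeed the existence of such a $y$ forces $z$ to be inner.

\medskip\noindent{\bf Type I: $z_\circ$ is outer, or $D'$ is near and $z_\circ\in[P,V]$.}
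By Lemma \ref{position} we have $0<\ell(z_\circ)<\ell_0$. Let $g$ take $V'$ to $V$ and $z_\circ$ to a point of $[P,V]$. If $D'$ is near and $z_\circ\in[P,V]$, we take the identity. The first line of (\ref{touch}) holds by Lemma \ref{ext}(d) and the definition of $f$.

Let $z$ be near $z_\circ$. If $D'$ is near and $z\in\cT_*$, then $g$ is the identity and (\ref{inner}) applies with $y=z$. In all other cases we claim that
\[f(z,t)\ge W(\dis(z,V'),t)\ge\Phi(gz,t).\]
The second inequality is Lemma \ref{ext}(c) for rotation about $V$, together with invariance under $r_2$. If $z$ is outer, the first holds because $W$ is nonincreasing. If $z$ is inner, which can happen when $V'$ is not its nearest free point, we use the competitor $E(\rho(z))$. It is closer to $V$ than $z$ is, since $z$ lies beyond the side $PV$. This proves (\ref{touch}).

\medskip\noindent{\bf Type II: $D'$ is near and $z_\circ\in\cT_*-[P,V]$.}
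Let $y_\circ\in\cT_*$ attain the maximum which defines $f(x_\circ)$. It differs from $O_*$ and $V$. Let $g$ be the rotation about $O_*$ taking $z_\circ$ to $y_\circ$. The first line of (\ref{touch}) holds by Lemma \ref{position}(d). Let $z$ be near $z_\circ$.

Suppose first that $y_\circ=z_\circ$. If $z\in\cT_*$ we apply (\ref{inner}) with $y=z$. Otherwise, by Lemma \ref{position}(a), $z_\circ$ lies on the side $O_*V$ and $z$ lies beyond that side. The mirror image $y$ of $z$ in the line $O_*V$ belongs to $\cT_*$. It is obtained from $z$ by a small rotation about $V$ which approaches $P$. So $f(z,t)\ge\Phi(y,t)\ge\Phi(z,t)$, by (\ref{inner}) and Lemma \ref{ext}(c).

Suppose now that $y_\circ\ne z_\circ$. Then $\dis(y_\circ,V)>\dis(z_\circ,V)$, so $y_\circ$ is not on the side $O_*V$, and (\ref{inner}) applies to every $y\in S(\rho(z))$ near $y_\circ$. Put $y=gz$. If $y$ lies beyond the side $O_*P$, we replace it by $r_4y$. This changes neither $\Phi(y,t)$ nor the distance to $O_*$. If now $y\in\cT_*$, we are done. Otherwise $y_\circ\in[P,V]$ and $y$ lies beyond the side $PV$. The angle $\angle O_*Py$ is then obtuse, whereas $\angle O_*PE$ is a right angle for $E=E(\rho(z))$. As $y$ and $E$ are equally far from $O_*$, we get $\dis(P,y)\le\dis(P,E)$. Rotate $r_2y$ about $P$ onto $[P,V]$, and then move it along this segment to $E$. The whole path stays near $y_\circ$. By Lemma \ref{ext}(c), (d) and (\ref{inner}),
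\[\Phi(gz,t)=\Phi(r_2y,t)\le\Phi(E,t)\le f(z,t).\]
This proves (\ref{touch}).

\medskip\noindent{\bf Points interior to the cell.}
Suppose that $x_\circ$ is interior to $\Cell(D)$. If $z_\circ$ is interior to $C$, then (\ref{touch}) holds on a full neighborhood of $x_\circ$. Otherwise $z_\circ$ is an interior point of a chord. It is then of Type I for both adjacent faces, and we can use the same $V'$ and the same $g$ for both. In either case $\Phi\circ g$ touches $f$ from below at $x_\circ$. By Lemma \ref{ext}(a), $f$ is supported there.

\medskip\noindent{\bf Points on a bisector.}
It remains to treat the case $\tanh t_\circ=\tau_{D'}(z_\circ)$. As $x_\circ\notin Z$, the point $z_\circ$ is interior to $C$, and a neighborhood of $x_\circ$ meets only $\Cell(D)$ and $\Cell(D')$. In this neighborhood $f\circ\iota=f$, and $f\ge\Phi\circ g$ on the side of $D$.

In both types we have $gz_\circ\in\cT$ and
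\begin{equation}\label{roof}
\tau_{D'}(g^{-1}V)=1/\sqrt3,\qquad\tau_{D'}(g^{-1}P)\ge1/2.
\end{equation}
In Type I the inequality holds because the ray from $V'$ through $z_\circ$ misses the interior of $U_0$. In Type II it is an equality. So $g^{-1}(V,h_4)$ lies on the bisector. The point $g^{-1}(P,h_3)$ lies on the closed side of $D$, and lies on the bisector in Type II.

By (\ref{roof}), the linear form $\tau_{D'}\circ g^{-1}$ is at least $\frac12(z_0-z_2)$ at $P$ and at $V$. It is strictly larger at $\xi$, where it is positive. Hence $\alpha_1(gx_\circ)\le0$, with strict inequality if $\alpha_2(gx_\circ)>0$. By (\ref{cyl2}), either $\theta(gx_\circ)>\pi/3$ or $gx_\circ$ is on the axis.

Let $\theta(gx_\circ)>\pi/3$, and let $x\in\Cell(D')$ be near $x_\circ$. Then
\[B(gx)=B(g\iota x),\qquad A(gx)\ge A(g\iota x).\]
In Type II the second relation is an equality, and in Type I we have $\alpha_4(gx_\circ)>0$. So Lemma \ref{ext}(b) gives
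\[\Phi(gx)\le\Phi(g\iota x)\le f(\iota x)=f(x).\]
Again $\Phi\circ g$ touches $f$ from below on a full neighborhood of $x_\circ$, and Lemma \ref{ext}(a) applies.

Finally let $gx_\circ$ be on the axis. The preimage of the axis under $g$ meets the bisector in the two distinct points $x_\circ$ and $g^{-1}(V,h_4)$, so it lies in the bisector. Hence the eigenfunction $\bar\varphi\circ g$ of Lemma \ref{ext}(a) is $\iota$-invariant. It agrees with $f$ at $x_\circ$. The inequality
\[f\ge\bar\varphi\circ g-O(\dis(\cdot,x_\circ)^3)\]
holds on the side of $D$, and therefore on both sides. Thus $f$ is supported at $x_\circ$.
\end{proof}

\section{The Covering Estimate}
\begin{prop}\label{cover}
Let $B_1,\ldots,B_m$ be disks which cover $\Lambda_\cP$. Then
\[f(x)\le\sum_{j=1}^m\sigma_{B_j}(x)^\delta\qquad\text{for all }x\in\HH.\]
\end{prop}
\begin{proof}
Let $Q=\{x:t_{B_j}(x)\ge0\text{ for all }j\}$. Outside $Q$ some $\sigma_{B_j}$ exceeds $\pi/2$, and the estimate follows from $f\le1$. Set
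\[G_j=\frac{e^{-(\delta-1)t_{B_j}}}{\cosh t_{B_j}}.\]
On functions of the distance $t$ to a plane, $\Delta=\partial_t^2+2\tanh t\,\partial_t$. It follows that $LG_j=0$. By (\ref{angle}), $G_j\le\sigma_{B_j}^\delta$ on $Q$. Also $\sum_jG_j\ge1$ on $\partial Q$.

Fix $o\in\HH$, and define
\[K(x)=\frac{\dis(o,x)}{\sinh\dis(o,x)}+\int_Z\frac{e^{-(\delta-1)\dis(x,y)}}{\sinh\dis(x,y)}\,dy,\]
where $dy$ is arc length. The first term is a smooth positive solution of $\Delta u=-u$. The integrand is a multiple of the Green function of $L$. The integral is finite and annihilated by $L$ off $Z$, and it tends to $+\infty$ at every point of $Z$. Since $\lambda<1$, we have $LK<0$ off $Z$.

Let $\epsilon>0$ and $G=\sum_jG_j+\epsilon K$. The ratio $f/G$, extended by $0$ on $Z$, is continuous on $Q$ and is at most $1$ on $\partial Q$. It also tends to $0$ at infinity in $Q$. Indeed, let points $x\in Q$ converge to $\zeta\in S^2$. Then $\zeta$ is in no $B_j$, so it is in some $D\in\cP$, and $t_D(x)=-\dis(o,x)+O(1)$. By Proposition \ref{basic}(a) and Corollary \ref{profile}, $f(x)=O(e^{-\delta\dis(o,x)})$. On the other hand $K(x)\ge e^{-\dis(o,x)}$, and $\delta>1$.

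Suppose that $c=\sup_Qf/G>1$. Then the supremum is attained at an interior point $x\notin Z$ of $Q$. Let $e$ be the function given by Proposition \ref{sub} at $x$. Near $x$ we have $e\le f\le cG$, with equality at $x$. Hence
\[0\le Le(x)\le c\,LG(x)<0,\]
a contradiction. So $f\le G$ on $Q-Z$. We let $\epsilon\to0$ and use continuity.
\end{proof}

\section{Proof of Main Theorem}
We return to arbitrary packings. Suppose that disks $B_j$ cover $\Lambda_\cP$, and fix $D\in\cP$. By compactness, $S^2$ is covered by finitely many of the $B_j$ and finitely many disks of $\cP$, among which we include $D$. This remains true if we shrink the chosen disks of $\cP$ other than $D$ slightly. They then have disjoint closures, and their signed distance functions have not decreased. Propositions \ref{basic} and \ref{cover} therefore give
\begin{equation}\label{final}
\sum_j\sigma_{B_j}(x)^\delta\ge\begin{cases}
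1&\text{if }t_{D'}(x)\ge h_4\text{ for all }D'\in\cP,\\
c_0&\text{if }t_{D'}(x)\ge t_D(x)=h_3\text{ for all }D'\in\cP.
\end{cases}
\end{equation}

\begin{proof}[Proof of Theorem \ref{content}]
If $\cP$ is empty, add a small disk to it. Now apply the first line of (\ref{final}) at the point $x$ whose visual metric is the spherical metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a disk $D_*$ which meets $\Lambda_\cP$ and has closure in $N$. If $D_*\subset\Lambda_\cP$ there is nothing to prove. Otherwise $D_*$ contains a point $\zeta\in\partial D$ for some $D\in\cP$. Let $B_0=S^2-\overline{D_*}$, and use the coordinates of $D$. As $z\in\Pi_D$ tends to $\zeta$, the angle $\sigma_{B_0}(z,h_3)$ tends to $0$. So there is a half-plane $H\subset\Pi_D$ such that
\[\sigma_{B_0}(z,h_3)^\delta\le c_0/2\qquad\text{for all }z\in H.\]

For $D'\in\cP-\{D\}$ consider the open set $\{z\in H:t_{D'}(z,h_3)<h_3\}$. These sets are pairwise disjoint by Lemma \ref{caps}. None of them is all of $H$. Indeed $D'$ is not complementary to $D$, so its closure meets $\partial D$ in at most one point, and $t_{D'}(z,h_3)\to\infty$ as $z$ tends to any other point of $\partial D$. Since $H$ is connected, some $z\in H$ lies in none of these sets. The point $x=(z,h_3)$ then satisfies the second condition in (\ref{final}).

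Let $B_1,B_2,\ldots$ be any disks covering $\Lambda_\cP\cap\overline{D_*}$. Together with $B_0$ they cover $\Lambda_\cP$. Hence
\[\sum_{j\ge1}\sigma_{B_j}(x)^\delta\ge c_0/2.\]
The point $x$ does not depend on the cover, and its visual metric is bi-Lipschitz equivalent to the spherical metric. Therefore $\cH^\delta(\Lambda_\cP\cap\overline{D_*})>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{melzak}]
The domain is connected, so it meets the residual set. By Theorem \ref{main} it contains a compact subset $\Lambda'$ of the residual set with $\cH^\delta(\Lambda')>0$. For small $\epsilon$, the $\epsilon$-neighborhood of $\Lambda'$ lies in the domain, and its area is at most
\[2\pi\sum_i\min(r_i^2,\epsilon r_i)=2\pi\epsilon^{2-\delta}\sum_ir_i^\delta\min\big((r_i/\epsilon)^{2-\delta},(\epsilon/r_i)^{\delta-1}\big).\]
If $\sum_ir_i^\delta<\infty$, this is $o(\epsilon^{2-\delta})$ by dominated convergence. Then $\Lambda'$ is covered by $o(\epsilon^{-\delta})$ disks of radius $2\epsilon$, so $\cH^\delta(\Lambda')=0$. This is a contradiction.
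\end{proof}

\begin{proof}[Proof of Corollary \ref{klein}]
Part (i) is Theorem \ref{main} for the packing formed by the components of $\Omega_\G$. In (ii), the group is geometrically finite, the components of $\Omega_\G$ are round disks, and $\Lambda_\G$ is not a circle. So $\mathfrak{D}_\G\ge\delta>1$. By Theorem \ref{sullivan} the bottom of the spectrum is
\[\mathfrak{D}_\G(2-\mathfrak{D}_\G)\le\delta(2-\delta).\]
Any torsion-free subgroup of finite index in $\G_A$ shows that both constants are optimal.
\end{proof}

\end{document}
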